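\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Codes from three-term progressions]{Locally decodable codes from three-term progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every odd prime $p$ there is a set $S\subseteq\F_p^n$ of size $n^{p+1-o(1)}$ such that the second differences of a function $\F_p^n\to\F_p$ in the directions of $S$ can be set to arbitrary constants. Earlier constructions, which use quadratic forms, stop at $\binom{n+1}{2}$ directions. It follows that dual functions of three-term progressions cannot be approximated by polynomial phases of degree $p$, which settles a case left open by Bri\"et and Labib. It also follows that a dense subset of $[N]$ can avoid any chosen part of a superpolylogarithmic set of common differences while using all the others. Finally, we obtain $3$-query locally decodable codes that query arithmetic progressions, use no matching vectors, and match Efremenko's bound on the length.
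\end{abstract}

\maketitle

\section{Introduction}

The lower bounds of Altman~\cite{Alt20} and Bri\"et~\cite{Bri21} for Szemer\'edi's theorem with random differences over finite fields rest on polynomial interpolation. Let $p$ be an odd prime, and for $F:\F_p^n\to\F_p$ write $\Delta_dF(x)=F(x+d)-F(x)$. For three-term progressions, the interpolation result can be stated as follows.

\begin{theorem}[Altman]\label{thm:altman}
Fix $\eps>0$ and let $S\subseteq\F_p^n$ consist of at most $(1-\eps)\binom{n+1}{2}$ independent uniformly random vectors. With probability $1-o(1)$, for every $b:S\to\F_p$ there is a quadratic form $F$ such that $\Delta_d^2F=b(d)$ for all $d\in S$.
\end{theorem}

We study how large a set of directions can be handled in this way when $F$ is an arbitrary function.

\begin{definition}[Interpolating set]
A set $S\subseteq\F_p^n$ is \emph{interpolating} if for every $b:S\to\F_p$ there is a function $F:\F_p^n\to\F_p$ such that
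\begin{equation}\label{eq:interp}
F(x)-2F(x+d)+F(x+2d)=b(d)\qquad\text{for all $x\in\F_p^n$ and $d\in S$.}
\end{equation}
\end{definition}

Quadratic forms cannot handle more than $\binom{n+1}{2}$ directions, and to our knowledge no larger interpolating set was known. Our main result gives much larger ones.

\begin{theorem}\label{thm:main}
Let $p$ be an odd prime, and let $L\geq1$ and $n\geq(8p^2L)^p2^L$ be integers. Then $\F_p^n$ contains an interpolating set of size $2^{(p+1)L}$. The function $F$ in~\eqref{eq:interp} can be taken to be a form of degree $p+1$ that depends linearly on $b$.
\end{theorem}

For fixed $p$, the largest permitted $L$ gives an interpolating set of size
\begin{equation}\label{eq:fixedp}
\Omega_p\big(n^{p+1}/(\log n)^{p(p+1)}\big).
\end{equation}
Up to the logarithms this is optimal for polynomials of degree $p+1$, since these span a space of dimension $O(n^{p+1})$. Lower degrees do no better than quadratics. Indeed, if $F$ has degree at most $p$ and satisfies~\eqref{eq:interp}, then the coefficient of $a^2$ in $a\mapsto F(ad)$ shows that $b/2$ is the restriction to $S$ of the quadratic part of $F$. We do not know if interpolating sets of superpolynomial size exist for fixed $p$.

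The proof starts from a $(p+1)$-linear form $T$ and sets $F(x)=T(x,\dots,x)$. If $T$ is symmetric, then the terms $a^2,\dots,a^{p-1}$ drop out of $F(x+ad)$, because $p$ divides the corresponding binomial coefficients. The same effect is used in the lifted codes of Guo, Kopparty and Sudan~\cite{GKS13}. But a symmetric $T$ only produces monomials $x_i^px_j$, which are quadratic as functions. The cancellation needs much less than symmetry: it is enough that $T$ is invariant under one $p$-cycle, and only when two of its arguments equal the same element of $S$. We construct such forms with arbitrary values on $S$. The tools come from topology. They are the Alexander--Whitney cup product, barycentric subdivision, and an equivariant labelling of a poset of the kind that appears in Ziegler's $\Z_p$-Tucker lemma~\cite{Zie02}.

\subsection{Szemer\'edi's theorem with random differences}
Let $G$ be an abelian group of order $N$. How many random elements of $G$ must be sampled so that every dense subset of $G$ contains a $k$-term arithmetic progression ($k$-AP) whose common difference was sampled? For uniform samples from $\F_p^n$, at least $\Omega(n^{k-1})$ are needed~\cite{Alt20,Bri21}, and Altman and Tung~\cite{AT26} recently improved the constant. Upper bounds that are polynomial in $N$ can be found in~\cite{BDG19,BG20,BC24,Dah26}. Theorem~\ref{thm:main} shows that for other sampling distributions the picture is very different, already for $k=3$.

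\begin{theorem}\label{thm:sets}
\begin{enumerate}
\item[(i)] Fix an odd prime $p$. There is a set $S\subseteq\F_p^n$ of size $n^{p+1-o(1)}$ with the following property. For every $R\subseteq S$ there is a set $A\subseteq\F_p^n$ of density $1/p$ that has no $3$-AP with common difference in $R$, and that contains a $p^{-2}$ fraction of the lines in direction $d$ for each $d\in S\setminus R$.
\item[(ii)] There is an absolute constant $c>0$ such that for all large $N$ there is a set $S\subseteq[N]$ of size
\[
|S|\geq\exp\Big(c\,\frac{(\log\log N)^2}{\log\log\log N}\Big)
\]
with the following property. For every $R\subseteq S$ there is a set $A\subseteq[N]$ with $|A|\geq cN$ that has no $3$-AP with common difference in $R$, and that has at least $cN$ $3$-APs with common difference $d$ for each $d\in S\setminus R$.
\end{enumerate}
\end{theorem}

In particular, take any sample of $|S|/2$ differences from $S$. Some dense set avoids all of them, although it contains many progressions for at least half of the differences in $S$. The arguments of~\cite{BDG19,BG20} apply to arbitrary sets of differences. Theorem~\ref{thm:sets} shows that no argument of this generality can give $O(n^2)$ in $\F_p^n$, or a polylogarithmic bound in the integers.

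We do not determine the threshold for \emph{uniform} samples, and interpolation cannot raise its order. To see this, suppose that $F$ satisfies~\eqref{eq:interp} and has degree $D\geq3$ when written with individual degrees below $p$. Some $(D-2)$-fold difference $Q$ of $F$ has degree exactly $2$, and $\Delta_d^2Q=0$ for $d\in S$. So a nonzero quadratic form vanishes on $S$. By a union bound, this is unlikely when $S$ consists of $C_pn^2$ uniform samples and $C_p$ is large.

A natural approach to the threshold is to approximate the \emph{dual functions}
\[
\phi(d)=\Exp_{x\in\F_p^n}f_0(x)f_1(x+d)\cdots f_{k-1}(x+(k-1)d),\qquad |f_i|\leq1,
\]
in the uniform norm by bounded combinations of polynomial phases of degree $k-1$. This is the finite-field form of a problem of Frantzikinakis~\cite[Problem~1]{Fra16}. Bri\"et and Labib~\cite{BL21} showed that for infinitely many primes such approximations fail for certain patterns other than arithmetic progressions. They left open the case of progressions, which is the one relevant to Szemer\'edi's theorem. Over the integers, Bri\"et and Green~\cite{BG22} gave a counterexample for $3$-APs that is built from quadratic forms in the digits, and so has no counterpart in $\F_p^n$. We settle the finite-field case for every odd prime. Write $\omega=e^{2\pi i/p}$.

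\begin{theorem}\label{thm:dual}
Fix an odd prime $p$. For all large $n$ there is a dual function $\phi$ on $\F_p^n$ with $k=3$ such that
\[
\Big\|\phi-\sum_jc_j\,\omega^{P_j}\Big\|_\infty\geq1-o(1)
\]
whenever the $P_j$ are polynomials of degree at most $p$ and $\sum_j|c_j|\leq n^{1/3}$.
\end{theorem}

Taking $f_3=\dots=f_{k-1}=1$ shows that approximation in degree $k-1$ fails for all $3\leq k\leq p$.

\subsection{Locally decodable codes}
One reason for the interest in these problems is the hope, raised in~\cite{BDG19,Bri21}, that arithmetic progressions might yield good locally decodable codes. An interpolating set of size $m$ in $\F_p^n$ gives a $3$-query code with $m$ message symbols. Theorem~\ref{thm:altman} gives length $\exp(O_p(\sqrt m))$, as do Reed--Muller codes, whereas~\eqref{eq:fixedp} gives length $\exp(m^{1/(p+1)+o(1)})$. Letting $p$ grow gives the following.

\begin{theorem}\label{thm:ldc}
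For every large $m$ there are a prime $p=O(\sqrt{\log m})$, an integer $n$ with
\[
p^n\leq\exp\exp\big(O(\sqrt{\log m\log\log m})\big),
\]
and a linear encoding of messages in $\F_p^m$ as functions $\F_p^n\to\F_p$ with the following property. If at most a $\delta$ fraction of a codeword is corrupted, then any given message symbol can be recovered with probability at least $1-3\delta$ by reading one random $3$-AP.
\end{theorem}

This matches, but does not improve, the length of Efremenko's codes~\cite{Efr12}, which to our knowledge are the shortest known for three queries. Those codes, like the earlier ones of Yekhanin~\cite{Yek08}, are built from matching vector families, and they take values in a field whose characteristic is coprime to the order of the group. In Theorem~\ref{thm:ldc} the group and the alphabet have the same characteristic. The codewords are forms of degree $p+1$ that are decoded along lines, in the spirit of the protocols of Woodruff and Yekhanin~\cite{WY07}.

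\section{Proof of Theorem~\ref{thm:main}}

Write $\Z_p=\Z/p\Z$. We index the $p+1$ arguments of a multilinear form by $I=\Z_p\cup\{\infty\}$. Let $\tau$ be the permutation of $I$ that fixes $\infty$ and sends $i\in\Z_p$ to $i+1$. It acts on tuples $\xi=(\xi_i)_{i\in I}$ by $(\tau\xi)_{\tau(i)}=\xi_i$. A tuple is \emph{degenerate} if two of its entries are equal.

Let $Z=\{0,1\}^{(p+1)L}$. If $\cL$ is a vector space of functions $Z\to\F_p$, let $\cL^{\otimes I}$ be the span of the functions $\xi\mapsto\prod_{i\in I}\varphi_i(\xi_i)$ on $Z^I$ with all $\varphi_i\in\cL$. The theorem is a consequence of the following proposition.

\begin{proposition}\label{prop:main}
There is a space $\cL$ of functions $Z\to\F_p$, of dimension at most $(8p^2L)^p2^L$, such that for every $y\in Z$ there is a $\lambda_y\in\cL^{\otimes I}$ satisfying
\begin{enumerate}
\item[(a)] $\lambda_y(z,\dots,z)=1[z=y]$ for all $z\in Z$;
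\item[(b)] $\lambda_y(\tau\xi)=\lambda_y(\xi)$ for all degenerate $\xi\in Z^I$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Extra coordinates can be ignored, so we may assume that $n=\dim\cL$. Choose a basis $\varphi_1,\dots,\varphi_n$ of $\cL$ and put
\[
d(z)=(\varphi_1(z),\dots,\varphi_n(z)),\qquad S=\{d(z):z\in Z\}.
\]
The set $S$ spans $\F_p^n$, because the $\varphi_j$ are linearly independent. Expanding $\lambda_y$ in this basis gives a $(p+1)$-linear form $T_y$ on $\F_p^n$ with
\[
T_y\big((d(\xi_i))_{i\in I}\big)=\lambda_y(\xi)\qquad\text{for all $\xi\in Z^I$.}
\]
By (a), the vectors $d(z)$ are distinct. Hence $|S|=2^{(p+1)L}$.

Let $F_y(x)=T_y(x,\dots,x)$. Fix $x\in\F_p^n$ and $d=d(z)$. For $J\subseteq I$, let $T_y[J]$ be the value of $T_y$ with $d$ in the positions in $J$ and $x$ in all other positions. Then
\[
F_y(x+ad)=\sum_{J\subseteq I}a^{|J|}\,T_y[J].
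\]
Write $x=\sum_{z'\in Z}\alpha(z')d(z')$. By multilinearity,
\[
T_y[J]=\sum_{\xi\,:\,\xi_i=z\text{ for }i\in J}\lambda_y(\xi)\prod_{i\notin J}\alpha(\xi_i).
\]
If $|J|\geq2$, then every $\xi$ in this sum is degenerate, and so (b) gives $T_y[\tau J]=T_y[J]$.

The subsets of $I$ fixed by $\tau$ are $\emptyset$, $\{\infty\}$, $\Z_p$ and $I$. All other subsets lie in orbits of size $p$. Each such orbit of sets with at least two elements therefore contributes zero, and
\[
F_y(x+ad)=F_y(x)+a\sum_{|J|=1}T_y[J]+a^p\,T_y[\Z_p]+a^{p+1}\,T_y[I].
\]
For $a\in\F_p$ we have $a^p=a$ and $a^{p+1}=a^2$. So this is a quadratic function of $a$ whose $a^2$-coefficient is $T_y[I]=1[z=y]$. Thus $\Delta_{d(z)}^2F_y=2\cdot1[z=y]$, and
\[
F=\tfrac12\sum_{y\in Z}b(d(y))F_y
\]
satisfies~\eqref{eq:interp}.
\end{proof}

The rest of this section proves Proposition~\ref{prop:main}. We begin with the space $\cL$. Split the coordinates of $Z$ into $C=[pL]$ and a set $C_\infty$ of size $L$. A set $U=\{u_1<\dots<u_j\}\subseteq C$ cuts $C\setminus U$ into consecutive, possibly empty, intervals $C_0(U),\dots,C_j(U)$. A set of coordinates is \emph{admissible} if, for some such $U$ with $j\leq p-1$, it equals either $U\cup C_\infty$ or
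\[
K(U,r)=U\cup\bigcup_{h=0}^j\{c\in C_h(U):c\equiv r_h\bmod p\}
\]
for some $r\in\Z_p^{j+1}$. Let $\cL$ be spanned by the functions on $Z$ that depend only on the coordinates in a single admissible set.

\begin{lemma}\label{lem:dim}
We have $\dim\cL\leq(8p^2L)^p2^L$.
\end{lemma}

\begin{proof}
There are at most $(pL+1)^{p-1}\leq(2pL)^p$ choices of $U$, and each gives at most $p^p+1\leq2p^p$ admissible sets. The interval $C_h(U)$ contributes at most $|C_h(U)|/p+1$ elements to $K(U,r)$. So every admissible set has at most $L+2p-1$ elements, and
\[
\dim\cL\leq(2pL)^p\cdot2p^p\cdot2^{L+2p-1}=(8p^2L)^p2^L.\qedhere
\]
\end{proof}

Degeneracy will be used through the next lemma. Let $\Pi$ be the set of partitions of $I$ in which some block has at least two elements and no block contains $\Z_p$. Every partition in $\Pi$ has at least $2$ and at most $p$ blocks.

\begin{lemma}\label{lem:label}
There is a map $\ell$ from the partitions of $I$ to $\Z_p$ such that $\ell(\tau\pi)=\ell(\pi)+1$ for all $\pi\in\Pi$.
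\end{lemma}

\begin{proof}
Suppose that $\tau\pi=\pi$. If distinct $i,i'\in\Z_p$ share a block, then so do $j$ and $j+i'-i$ for every $j\in\Z_p$. Since $p$ is prime, $\Z_p$ then lies in one block. The same conclusion holds if $\infty$ shares a block with an element of $\Z_p$. Hence $\pi\notin\Pi$.

It follows that $\Pi$ is a union of orbits of size $p$. Choose a representative $\pi$ of each orbit and put $\ell(\tau^s\pi)=s$. Outside $\Pi$, put $\ell=0$.
\end{proof}

Next we need a telescoping identity. A \emph{$j$-cochain} is a function $\Z_p^{j+1}\to\F_p$. For a $j$-cochain $f$ and a $k$-cochain $g$, define the coboundary and the cup product by
\begin{align*}
(\delta f)(s_0,\dots,s_{j+1})&=\sum_{h=0}^{j+1}(-1)^hf(s_0,\dots,\widehat{s_h},\dots,s_{j+1}),\\
(f\smile g)(s_0,\dots,s_{j+k})&=f(s_0,\dots,s_j)\,g(s_j,\dots,s_{j+k}),
\end{align*}
where the hat marks an omitted entry. The cup product is associative, $\delta\delta=0$, and
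\[
\delta(f\smile g)=\delta f\smile g+(-1)^jf\smile\delta g;
\]
see~\cite[Lemma~3.6]{Hat02}.

Suppose that we are given a $0$-cochain $a_c$ for each $c\in C$. For $U=\{u_1<\dots<u_j\}\subseteq C$, define the $j$-cochain $\beta_U=g_1\smile\dots\smile g_{pL}$, where $g_c=\delta a_c$ if $c\in U$ and $g_c=a_c$ otherwise. Explicitly,
\begin{equation}\label{eq:beta}
\beta_U(s_0,\dots,s_j)=\prod_{h=1}^j\big(a_{u_h}(s_h)-a_{u_h}(s_{h-1})\big)\prod_{h=0}^j\ \prod_{c\in C_h(U)}a_c(s_h).
\end{equation}
For a sequence $\bc=(c_1,\dots,c_j)\in C^j$, put $\beta_\bc=0$ if $\bc$ has a repeated entry. Otherwise put $\beta_\bc=\pm\beta_{\{c_1,\dots,c_j\}}$, with the sign of the permutation that sorts $\bc$. By the product rule,
\[
\delta\beta_U=\sum_{c\notin U}(-1)^{|\{u\in U\,:\,u<c\}|}\beta_{U\cup\{c\}},
\]
which is the same as
\begin{equation}\label{eq:dbeta}
\delta\beta_\bc=\sum_{c\in C}\beta_{(c,c_1,\dots,c_j)}.
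\end{equation}

Suppose also that we are given a label $\ell_V\in\Z_p$ for each nonempty $V\subseteq C$. For $\bc\in C^j$ and $h\leq j$, abbreviate $\ell_h=\ell_{\{c_1,\dots,c_h\}}$. For $s,s'\in\Z_p$ define
\[
X_j(s)=\sum_{\bc\in C^j}\beta_\bc(s,\ell_1,\dots,\ell_j),\qquad
Y_j(s,s')=\sum_{\bc\in C^j}(\delta\beta_\bc)(s,s',\ell_1,\dots,\ell_j).
\]

\begin{lemma}\label{lem:tele}
For every $k\geq0$ and all $s,s'\in\Z_p$,
\[
\sum_{j=0}^k\big(X_j(s')-X_j(s)\big)=Y_k(s,s').
\]
\end{lemma}

\begin{proof}
The case $k=0$ is the definition of $\delta$. For $j\geq1$, expanding the coboundary gives
\[
Y_j(s,s')=X_j(s')-X_j(s)+\sum_{h=1}^j(-1)^{h+1}\sum_{\bc\in C^j}\beta_\bc(s,s',\ell_1,\dots,\widehat{\ell_h},\dots,\ell_j).
\]
If $h<j$, then exchanging $c_h$ and $c_{h+1}$ negates $\beta_\bc$ and changes no label other than the omitted one. So the inner sum vanishes.

If $h=j$, then the remaining labels do not depend on $c_j$. Moreover,
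\[
(-1)^{j+1}\beta_\bc=\beta_{(c_j,c_1,\dots,c_{j-1})}.
\]
Summing over $c_j$ and applying~\eqref{eq:dbeta} shows that this term equals $Y_{j-1}(s,s')$. Hence $Y_j(s,s')-Y_{j-1}(s,s')=X_j(s')-X_j(s)$, and the lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
The bound on the dimension is Lemma~\ref{lem:dim}. Fix $y\in Z$. Given $\xi\in Z^I$, define
\[
a_c(s)=1[\xi_{c+s}(c)=y(c)]\qquad(c\in C,\ s\in\Z_p),
\]
where the index $c+s$ is taken modulo $p$. For nonempty $V\subseteq C$, let $\pi_V(\xi)$ be the partition of $I$ in which $i$ and $i'$ share a block exactly when $\xi_i$ and $\xi_{i'}$ agree on $V$. Put $\ell_V=\ell(\pi_V(\xi))$, with $\ell$ as in Lemma~\ref{lem:label}. Using these cochains and labels, set
\[
\Lambda_s(\xi)=\sum_{j=0}^{p-1}X_j(s),\qquad
\lambda_y(\xi)=\Lambda_0(\xi)\prod_{c\in C_\infty}1[\xi_\infty(c)=y(c)].
\]
The term $X_0(s)=\prod_ca_c(s)$ reads each coordinate from just one entry of $\xi$, but it depends on $s$. The other terms read a few more coordinates and serve to remove this dependence.

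We first check that $\lambda_y\in\cL^{\otimes I}$. Fix $j\leq p-1$ and a sequence $\bc\in C^j$ with distinct entries, and let $U$ be its set of entries. With $s_0=0$,
\[
\beta_\bc(0,\ell_1,\dots,\ell_j)=\sum_{s_1,\dots,s_j\in\Z_p}1[\ell_1=s_1,\dots,\ell_j=s_j]\;\beta_\bc(s_0,\dots,s_j).
\]
The indicator depends only on the restrictions of the entries of $\xi$ to $U$. By~\eqref{eq:beta}, the factor $\beta_\bc(s_0,\dots,s_j)$ does not depend on $\xi_\infty$, and for $i\in\Z_p$ it depends on $\xi_i$ only through the coordinates in $K(U,r)$, where $r_h=i-s_h$. Hence $\lambda_y$ is a sum of functions each of which depends only on $(\xi_i|_{K_i})_{i\in I}$ for some admissible sets $K_i$. Such a function is a linear combination of products $\prod_i1[\xi_i|_{K_i}=v_i]$, and so it lies in $\cL^{\otimes I}$.

Call $c\in C$ \emph{active} if $\xi_i(c)$ is not constant as $i$ ranges over $\Z_p$. Two facts are immediate from~\eqref{eq:beta}.
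\begin{enumerate}
\item[(1)] $\beta_\bc=0$ unless all entries of $\bc$ are active.
\item[(2)] $\beta_\bc$ vanishes whenever two consecutive arguments are equal.
\end{enumerate}
If $\xi=(z,\dots,z)$, then no coordinate is active. By (1), only $X_0$ contributes, and we obtain (a).

Now let $\xi$ be degenerate. Then $\pi_V(\xi)\in\Pi$ for every nonempty set $V$ of active coordinates. Let $\bc\in C^p$ have active entries. The $p$ partitions $\pi_{\{c_1,\dots,c_h\}}(\xi)$, for $h\in[p]$, successively refine one another, and their numbers of blocks lie in $\{2,\dots,p\}$. Two consecutive ones must therefore coincide, and so $\ell_h=\ell_{h+1}$ for some $h$. By (1), (2) and~\eqref{eq:dbeta}, it follows that $X_p$ and $Y_p$ vanish identically. Lemma~\ref{lem:tele} with $k=p$ now gives
\begin{equation}\label{eq:indep}
\Lambda_s(\xi)=\Lambda_{s'}(\xi)\qquad\text{for all $s,s'\in\Z_p$.}
\end{equation}

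Finally, replace $\xi$ by $\tau\xi$. The active coordinates stay the same, and $a_c(s)$ becomes $a_c(s-1)$. Also $\pi_V(\tau\xi)=\tau\pi_V(\xi)$. So by Lemma~\ref{lem:label}, the label of every nonempty set of active coordinates increases by $1$. Together with (1), this shows that $\Lambda_1(\tau\xi)=\Lambda_0(\xi)$. The tuple $\tau\xi$ is also degenerate, and so~\eqref{eq:indep} gives $\Lambda_0(\tau\xi)=\Lambda_0(\xi)$. Since $(\tau\xi)_\infty=\xi_\infty$, this proves (b).
\end{proof}

\section{Proofs of Theorems~\ref{thm:sets}, \ref{thm:dual} and~\ref{thm:ldc}}

When $p$ is allowed to grow, we apply Theorem~\ref{thm:main} with $L=p\lceil\log_2p\rceil$ and $n=(8p^2L)^p2^L$. The resulting interpolating set $S\subseteq\F_p^n$ satisfies
\begin{equation}\label{eq:growing}
\log n=O(p\log p)\qquad\text{and}\qquad\log|S|\geq p^2\log p,
\end{equation}
where the implied constant is absolute. To count progressions we use the following lemma.

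\begin{lemma}\label{lem:uniform}
Let $S_0\subseteq\F_p^{n-3}$ be interpolating and let $S=S_0\times\{(1,0,0)\}$. For every $b:S\to\F_p$ there is an $F$ satisfying~\eqref{eq:interp} such that, for each $d\in S$, the pair $(F(x),F(x+d))$ is uniformly distributed over $\F_p^2$ when $x\in\F_p^n$ is uniform.
\end{lemma}

\begin{proof}
Take $F_0$ satisfying~\eqref{eq:interp} for $S_0$ and the corresponding values of $b$. Put $F(x_0,u,v,w)=F_0(x_0)+uv+w$. For $d=(d_0,1,0,0)$ we have $\Delta_dF=\Delta_{d_0}F_0(x_0)+v$, and so $\Delta_d^2F=b(d)$. For fixed $x_0$ and $u$, the map $(v,w)\mapsto(F,\Delta_dF)$ is a bijection of $\F_p^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sets}]
For (i), take $S$ as in Lemma~\ref{lem:uniform}, with $S_0$ of the size given in~\eqref{eq:fixedp}. Apply the lemma with $b=1_R$ and let $A=F^{-1}(0)$, which has density $1/p$. By~\eqref{eq:interp}, $A$ has no $3$-AP with common difference in $R$. If $d\in S\setminus R$, then $F$ is affine on each line in direction $d$. The line through $x$ thus lies in $A$ exactly when $F(x)=F(x+d)=0$, and this has probability $p^{-2}$.

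For (ii) we pass to the integers by means of digits, as in~\cite{BG22}. Take $S\subseteq\F_p^n$ as in Lemma~\ref{lem:uniform} and satisfying~\eqref{eq:growing}, and put $M=8np$. Then $\log\log M^n=O(p\log p)$. By Bertrand's postulate we can therefore choose $p$ of order $\log\log N/\log\log\log N$ such that $M^n\leq N$. For $d\in S$, regard the entries of $d$ as integers in $\{0,\dots,p-1\}$ and put
\[
\tilde d=\sum_{i=1}^nd_iM^{i-1}.
\]
These are distinct elements of $[N]$, and by~\eqref{eq:growing} there are as many of them as claimed.

Given $R\subseteq S$, apply Lemma~\ref{lem:uniform} with $b=\frac{p-1}{2}1_R$. Let $r=\lfloor(p-2)/8\rfloor$ and let $J\subseteq\F_p$ be the image of $\{-r,\dots,r\}$. Then $|J|\geq p/9$. Since $4r<(p-1)/2$, there are no $u,v,w\in J$ with $u-2v+w=(p-1)/2$.

Let $N'\geq N/2$ be the largest multiple of $M^n$ not exceeding $N$. For $0\leq x<N'$, call the $n$ lowest base-$M$ digits of $x$ its \emph{low digits}, and let $\bar x\in\F_p^n$ be their reduction modulo $p$. Define
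\[
A=\{0\leq x<N':\text{all low digits of $x$ are less than $M-2p$, and $F(\bar x)\in J$}\}.
\]
If $x\in A$, then adding $\tilde d$ or $2\tilde d$ to $x$ causes no carries. So $x$, $x+\tilde d$ and $x+2\tilde d$ reduce to $\bar x$, $\bar x+d$ and $\bar x+2d$. By~\eqref{eq:interp}, they cannot all lie in $A$ when $d\in R$.

For the lower bounds, consider the integers $0\leq x<N'$ whose low digits are all less than $M-4p$. There are $(1-\frac1{2n})^nN'\geq N/4$ of them. For a uniformly random such $x$, the vector $\bar x$ is uniform, because $p$ divides $M$. This gives $|A|\geq N/36$.

For such $x$, the integers $x+\tilde d$ and $x+2\tilde d$ are less than $N'$ and their low digits are less than $M-2p$. If $d\notin R$, then $(F(\bar x),F(\bar x+d),F(\bar x+2d))$ is uniformly distributed over the $p^2$ possibly trivial $3$-APs in $\F_p$. At least $|J|^2/2$ of these lie in $J$. So $A$ has at least $N/648$ $3$-APs with common difference $\tilde d$. Translating $A$ by $1$ places it in $[N]$.
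\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dual}]
Let $S\subseteq\F_p^n$ be an interpolating set of the size given in~\eqref{eq:fixedp}, and let $\eta=n^{-2/5}$. Choose $b:S\to\F_p$ uniformly at random. For a fixed polynomial $P$, Hoeffding's inequality gives
\[
\Pr\Big[\big|\Exp_{d\in S}\,\omega^{P(d)-b(d)}\big|>\eta\Big]\leq4e^{-\eta^2|S|/4}.
\]
There are at most $p^{(n+1)^p}$ polynomials of degree at most $p$, while $\eta^2|S|\geq n^{p+1/5-o(1)}$. So for large $n$ we can fix a $b$ for which all these averages are at most $\eta$ in absolute value.

Take $F$ satisfying~\eqref{eq:interp}, and let $\phi$ be the dual function with $f_0=f_2=\omega^F$ and $f_1=\omega^{-2F}$. Then $\phi=\omega^b$ on $S$. If $\psi=\sum_jc_j\omega^{P_j}$ is as in the theorem, then
\[
\|\phi-\psi\|_\infty\geq\big|\Exp_{d\in S}\,(\phi(d)-\psi(d))\,\omega^{-b(d)}\big|\geq1-\eta\,n^{1/3}=1-o(1).\qedhere
\]
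\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ldc}]
Let $p$ be the least odd prime with $p^2\log p\geq\log m$. By Bertrand's postulate, $p=O(\sqrt{\log m/\log\log m})$. Take $S\subseteq\F_p^n$ as in~\eqref{eq:growing} and discard elements until $|S|=m$. Then
\[
\log\log p^n=O(p\log p)=O\big(\sqrt{\log m\log\log m}\big).
\]
Identify messages with functions $b:S\to\F_p$, and encode $b$ by the function $F$ from Theorem~\ref{thm:main}, which depends linearly on $b$. To recover $b(d)$, choose $x\in\F_p^n$ uniformly, read the positions $x$, $x+d$ and $x+2d$, and evaluate the left-hand side of~\eqref{eq:interp}. Each of the three positions is uniformly distributed, so the probability that any of them is corrupted is at most $3\delta$.
\end{proof}

\begin{thebibliography}{BDG19}

\bibitem[Alt20]{Alt20}
D.~Altman. On Szemer\'edi's theorem with differences from a random set. \emph{Acta Arith.} 195, 2020.

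\bibitem[AT26]{AT26}
D.~Altman and N.~Tung. Randomly piercing algebraic sets. arXiv:2606.19677, 2026.

\bibitem[Bri19]{Bri21}
J.~Bri\"et. Subspaces of tensors with high analytic rank. arXiv:1908.04169, 2019.

\bibitem[BC23]{BC24}
J.~Bri\"et and D.~Castro-Silva. On the threshold for Szemer\'edi's theorem with random differences. arXiv:2304.03234, 2023.

\bibitem[BDG19]{BDG19}
J.~Bri\"et, Z.~Dvir and S.~Gopi. Outlaw distributions and locally decodable codes. \emph{Theory Comput.} 15, 2019.

\bibitem[BG20]{BG20}
J.~Bri\"et and S.~Gopi.Aussian width bounds with applications to arithmetic progressions in random settings. \emph{Int. Math. Res. Not.}, 2020.

\bibitem[BG22]{BG22}
J.~Bri\"et and B.~Green. Multiple correlation sequences not approximable by nilsequences. \emph{Ergodic Theory Dynam. Systems} 42, 2022.

\bibitem[BL21]{BL21}
J.~Bri\"et and F.~Labib. High-entropy dual functions over finite fields and locally decodable codes. \emph{Forum Math. Sigma} 9, 2021.

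\bibitem[Dah26]{Dah26}
G.~Dahia. Szemer\'edi's theorem with random differences and arithmetic Kakeya. arXiv:2610.18859, 2026.

\bibitem[Efr12]{Efr12}
K.~Efremenko. 3-query locally decodable codes of subexponential length. \emph{SIAM J. Comput.} 41, 2012.

\bibitem[Fra16]{Fra16}
N.~Frantzikinakis. Some open problems on multiple ergodic averages. \emph{Bull. Hellenic Math. Soc.} 60, 2016.

\bibitem[GKS13]{GKS13}
A.~Guo, S.~Kopparty and M.~Sudan. New affine-invariant codes from lifting. In \emph{Proc. ITCS}, 2013.

\bibitem[Hat02]{Hat02}
A.~Hatcher. \emph{Algebraic Topology}. Cambridge University Press, 2002.

\bibitem[WY07]{WY07}
D.~Woodruff and S.~Yekhanin. A geometric approach to information-theoretic private information retrieval. \emph{SIAM J. Comput.} 37, 2007.

\bibitem[Yek08]{Yek08}
S.~Yekhanin. Towards 3-query locally decodable codes of subexponential length. \emph{J. ACM} 55, 2008.

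\bibitem[Zie02]{Zie02}
G.~M. Ziegler. Generalized Kneser coloring theorems with combinatorial proofs. \emph{Invent. Math.} 147, 2002.

\end{thebibliography}

\end{document}
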